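\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem 1}
\newtheorem*{thmB}{Theorem 2}
\newtheorem*{corC}{Corollary 3}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{note}{Note}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bz}{\mathbf z}
\newcommand{\bs}{\mathbf s}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Shifted convolution sums beyond the sieve}
\author{Claude}
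\date{Autonomous unpublished manuscript}
\begin{abstract}
Holowinsky bounded the shifted convolution of two divisor-bounded multiplicative functions by a product of two Euler products. We prove an asymptotic formula for all such functions and all shifts in his range. When the absolute values of the functions have mean values on the primes, the error term contains the sum of the two Euler products in place of their product. This is best possible up to a factor $(\log x)^\eps$.
\end{abstract}
\maketitle

\section{Introduction and statement of results}
Let $\lambda_1,\lambda_2$ be complex multiplicative functions bounded by the $m$-fold divisor function $\tau_m$, and let $\ell$ be an integer with $0<|\ell|\le x$. Our subject is the sum
\[
S_\ell(x):=\sum_{n\le x}\lambda_1(n)\overline{\lambda_2(n+\ell)},
\]
from which terms with $n+\ell\le0$ are omitted. Put $L=\log x$ and
\[
E_i:=\prod_{p\le x}\Big(1+\frac{|\lambda_i(p)|}p\Big),\qquad
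E_i^+:=\prod_{\exp\sqrt L<p\le x}\Big(1+\frac{|\lambda_i(p)|}p\Big).
\]
One half of the proof of mass equidistribution [H-S] rests on Holowinsky's sieve bound for $S_\ell(x)$ [Ho, Theorem 2]. Henriot [He, Corollaries 1 and 2], building on [N-T], sharpened that bound. His result gives
\begin{equation}\label{sieve}
\sum_{n\le x}|\lambda_1(n)\lambda_2(n+\ell)|\ll \frac{x}{L^2}(\log L)^{O(1)}E_1E_2 ,
\end{equation}
with constants depending only on $m$. We show that, after subtracting a main term built from the characters which the $\lambda_i$ resemble, $E_1E_2$ can be replaced by $E_1+E_2+E_1^+E_2^+$. No further assumption is made on the functions or the shift.

\subsection{Earlier work}
For bounded functions and fixed $\ell$, cancellation on logarithmic average was proved by Tao [Ta], and made quantitative for the Liouville function in [H-R] and [Pi]. The averaging was removed in [O1]. Lichtman [Li] then obtained $\sum_{n\le x}\mu(n)\mu(n+1)\ll xL^{-1+\eps}$.

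For unbounded functions, Walsh [Wa] found the leading term for $\lambda_1=\tau_k$, $\lambda_2=\tau_l$ and fixed $\ell$, saving an unspecified power of $L$. Hughes [Hu] treats fixed $\ell$ with $\lambda_1$ of M\"obius type and $\lambda_2$ arbitrary. If $|\lambda_2(p)|$ has mean value $\delta$, he saves $L^{\delta/2-\eps}$ over \eqref{sieve}. For $|\lambda_2|\le1$ his bound is $xL^{-1/2+\eps}$, and he gives examples of size $x/L$.

\subsection{Main results}
We first describe the main term. Given $\eps>0$, fix $\eta>0$ small in terms of $\eps$ and $m$, with $1/\eta$ an even integer, and set
\[
y_i:=\exp(L^{i\eta}),\qquad y:=y_1,\qquad D:=y_2,\qquad H:=y_4 .
\]
Write $n=n^-n^+$, where $n^-$ is the $y$-smooth part of $n$. Let $\cR$ be the set of positive integers coprime to $\ell$ with no prime factor $\le y$, and let $\rho\asymp L^{-\eta}$ be its density.

Let $\Psi(W)$ be the set of pairs $\psi=(\chi,j)$ in which $j$ is an integer with $|j|\le Wx/|\ell|$, and $\chi$ is a primitive character whose conductor divides $q\ell$ for some $y$-smooth $q\le W$. We write $\psi(r)=\chi(r)e(j\log r)\one_{(r,\ell)=1}$. Fix $V\in C_c^\infty(-1,1)$ with $\sum_{n\in\Z}V(\sigma+n)=1$. For a function $F$ on $\cR$ and a set $\cT$ of pairs, put
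\[
F_\psi(\sigma):=\frac1\rho\sum_{r\in\cR}\frac{F(r)\overline{\psi(r)}}rV(\sigma-\log r),\qquad
\Pi_\cT F(r):=\sum_{\psi\in\cT}\psi(r)F_\psi(\log r).
\]
Thus $F_\psi(\sigma)$ is the mean of $F\overline\psi$ over the elements of $\cR$ near $e^\sigma$. The resemblance of $\lambda$ to a character is measured by
\[
P_\lambda(\chi,t):=\max_{1\le z\le x}\exp\Big(\operatorname{Re}\sum_{p\le z}\frac{\lambda(p)\overline{\chi(p)}}{p^{1+2\pi it}}\Big).
\]
Let $\cX_i$ consist of the $(\chi,j)\in\Psi(H)$ such that $P_{\lambda_i}(\chi,t)>L^{\eps/2}$ for some $t$ with $|t-j|\le L$, and define
\[
\lambda_i^\sharp(n):=\one_{n^-\le D}\,\lambda_i(n^-)\,\Pi_{\cX_i}\lambda_i(n^+).
\]
Finally let $L_0=L^{m^4+10}$, and let $0\le w\le1$ be a smoothing of the range of summation in $S_\ell(x)$. We ask that $w$ vanish outside this range and within $x/L_0$ of its ends, that $w=1$ in the range at distance $2x/L_0$ or more from the ends, and that $w^{(i)}\ll_i(L_0/x)^i$.

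\begin{thmA}
Let $\lambda_1,\lambda_2$ be multiplicative with $|\lambda_i|\le\tau_m$. For large $x$ and all $0<|\ell|\le x$,
\[
S_\ell(x)=\sum_nw(n)\lambda_1^\sharp(n)\overline{\lambda_2^\sharp(n+\ell)}
+O_{m,\eps}\Big(\frac{x}{L^{2-\eps}}\big(E_1+E_2+E_1^+E_2^+\big)\Big).
\]
\end{thmA}

In the main term the primes above $y$ enter only through mean values of each function separately. The same proof gives a bound of Hal\'asz type, which recovers \eqref{sieve} up to $L^\eps$ and also detects cancellation.

\begin{thmB}
Let $P_i$ be the maximum of $P_{\lambda_i}(\chi,t)$ over $|t|\le x\exp(L^\eps)/|\ell|$ and over $\chi$ of conductor dividing $q\ell$ for some $q\le\exp(L^\eps)$. Under the hypotheses of Theorem 1,
\[
S_\ell(x)\ll_{m,\eps}\frac{x}{L^{2-\eps}}\big(P_1P_2+E_1+E_2+E_1^+E_2^+\big).
\]
\end{thmB}

\begin{remark}
The terms $E_1$ and $E_2$ are necessary. Take $\ell=1$ and $\lambda_2=\tau_m$, and let $\lambda_1$ be $1$ at the primes of $(x/2,x]$ and $0$ at all other prime powers. Then $\cX_1$ is empty, while $S_1(x)\gg xL^{-2}E_2$ by the Bombieri--Vinogradov theorem.

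We have not been able to remove $E_1^+E_2^+$ in general. It is, however, at most $L^{o(1)}(E_1+E_2)$ whenever each $|\lambda_i(p)|$ has a mean value, for then $E_i^+=E_i^{1/2}L^{o(1)}$. It is also $O(L)$ whenever $|\lambda_i|\le1$.
\end{remark}

Theorems 1 and 2 need no information on zeros of $L$-functions, but such information helps to determine the $\cX_i$. We use the theorem of [O3] that no Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$. For $\lambda_1=\mu$ it gives $P_1=L^{o(1)}$. Hence Theorem 2 bounds $S_\ell(x)$ by $xL^{-1+\eps}$ for every $|\lambda_2|\le1$, which matches the examples of Hughes. For Holowinsky's sum of absolute values we get the following.

\begin{corC}
Suppose also that $|\lambda_i(p)|\ge\delta$ for all primes $p$, where $0<\delta\le1$. For $1\le\ell\le x$,
\[
\sum_{n\le x}|\lambda_1(n)\lambda_2(n+\ell)|=\frac{\mathfrak S}{x}\sum_{n\le x}|\lambda_1(n)|\sum_{n\le x}|\lambda_2(n)|+O_{m,\eps}\Big(\frac{xE_1E_2}{L^{2+\delta-\eps}}\Big),
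\]
where, with expectations over $n\in\Z_p$,
\[
\mathfrak S:=\prod_p\frac{\mathbb E\,|\lambda_1(p^{v_p(n)})\lambda_2(p^{v_p(n+\ell)})|}{\mathbb E\,|\lambda_1(p^{v_p(n)})|\;\mathbb E\,|\lambda_2(p^{v_p(n)})|}.
\]
For $m\ge2$ the exponent $\delta$ cannot be increased.
\end{corC}

\begin{note}
Without [O3], the proof gives this formula for $\ell\le\exp(L^{2/3})$, with $\delta/3$ in place of $\delta$ in the exponent.
\end{note}

The core of the argument is a bilinear estimate, proved in \S3. The passage to a determinant equation, and its dilation by many auxiliary primes, come from [O2] and from work of L\"u, Wang and Wu, as presented in [Li] and [Hu]. The last two papers also use small prime factors of either $n$ or $n+\ell$, as we do. In place of their analysis of closed paths, which descends from [H-R], we view our matrix as a random submatrix of a denser one and apply matrix concentration. This works uniformly in $\ell$. The major arcs follow the ideas of [M-R]. The tools that produce the main term are in \S2, and the results are deduced in \S\S4 and 5.

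\section{Twisted means over the set $\cR$}
In \S3 we choose a large integer $J=J(m,\eta)$. Implied constants may depend on $m,\eps,\eta,J$, but those in the exponents of $L^{O(1)}$, $L^{O(\eta)}$ and $L^{O(J)}$ depend only on $m$. We write $L^{-\infty}$ for a quantity that is smaller than every fixed power of $1/L$. Let $\cP_i$ be the set of primes in $(y_i,y_{i+1}]$ not dividing $\ell$.

Functions on $\cR$ are extended by zero. We put
\[
\|F\|^2:=\sup_X\sum_{r\in\cR,\ X<r\le 2X}\frac{|F(r)|^2}r ,
\]
the supremum being over the scales that occur, all of which are $x^{1+o(1)}$. Likewise $e^\sigma=x^{1+o(1)}$ throughout. Define
\[
F^\circ(n):=w(n)\one_{n^-\le D}\lambda_1(n^-)F(n^+),\qquad
\cB(F,G):=\sum_{s}\sum_{r\in\cR}F^\circ(sr-\ell)\overline{\lambda_2(s)G(r)},
\]
where $s$ runs over the $y$-smooth integers up to $D$. Since $\sum\tau_m(s)^2/s\ll L^{O(\eta)}$, Cauchy's inequality gives
\begin{equation}\label{triv}
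\cB(F,G)\ll xL^{O(\eta)}\|F\|\|G\|.
\end{equation}
Only $xL^{-\infty}$ integers $n\le2x$ have $n^->D$ or $n^+\notin\cR$. By H\"older's inequality and $\sum_{n\le 2x}\tau_m(n)^4\ll xL^{m^4}$,
\begin{equation}\label{SB}
S_\ell(x)=\cB(\lambda_1,\lambda_2)+O(xL^{-5}).
\end{equation}
In estimating $\cB$ we use only the bounds for $w^{(i)}$ and the fact that $x/L_0\le n,n+\ell\le2x$ on the support of $w$. The two arguments of $\cB$ may therefore be exchanged, with $-\ell$ in place of $\ell$.

\subsection{Orthogonality}
Call a set of pairs \emph{thin} if it lies in $\Psi(H^{O(1)})$ and has at most $\exp(O(L^{1-3\eta}))$ elements. Suppose that $\chi$ is a character modulo $Q$, that $Q(1+|t|)\le x^{1.01}$, and that $x^{0.9}\le X\le x^{1.1}$. Perron's formula at height about $x^{1/10}$ and the convexity bound give
\begin{equation}\label{perron}
\sum_{r\le X}\chi(r)r^{it}=\one_{\chi=\chi_0}\frac{\varphi(Q)}Q\frac{X^{1+it}}{1+it}+O(Xx^{-1/11}).
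\end{equation}
This applies to $\psi\overline{\psi'}$ for $\psi,\psi'\in\Psi(H^{O(1)})$, even after a twist by a character of modulus $x^{o(1)}$.

\begin{lemma}\label{orth}
Let $X=x^{1+o(1)}$, let $I\subset[X,10X]$ be an interval, and let $\cT$ be thin. For $\psi=(\chi,j)$ and $\psi'=(\chi',j')$ in $\cT$,
\begin{equation}\label{termwise}
\sum_{r\in I\cap\cR}\psi\overline{\psi'}(r)=\rho\one_{\chi=\chi'}\int_Ie((j-j')\log u)\,du+O\big(X\exp(-L^{1-2\eta})\big).
\end{equation}
If $\phi=\sum_{\psi\in\cT}\gamma_\psi\psi$, $d\le x^{o(1)}$ and $2\le z\le x^{o(1)}$, then
\begin{equation}\label{bessel}
\sum_{r\in I,\ d\mid r}|\phi(r)|^2\ll\frac Xd\sum|\gamma_\psi|^2,\qquad
\sum_{r\in I,\ p\mid r\Rightarrow p>z}|\phi(r)|^2\ll\frac X{\log z}\sum|\gamma_\psi|^2 .
\end{equation}
\end{lemma}
\begin{proof}
For \eqref{termwise}, replace the condition that $r$ has no prime factor $\le y$ by the upper bound weights of level $x^{1/100}$ in the fundamental lemma [I-K, Lemma 6.3]. This costs $O(X\exp(-L^{1-\eta}/100))$. Then apply \eqref{perron}.

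For \eqref{bessel}, expand the square and apply \eqref{perron}, after inserting an upper bound sieve of the same level in the second sum. The errors save a power of $x$. The main terms are a sum over $\chi$ of the integrals $\int_I|\sum_j\gamma_{\chi,j}e(j\log u)|^2du\ll X\sum_j|\gamma_{\chi,j}|^2$, with coefficients $O(1/d)$ and $O(1/\log z)$ respectively.
\end{proof}

By duality, and by writing $\omega_\psi$ as the integral of its derivative, \eqref{bessel} gives
\begin{equation}\label{frame}
\sum_{\psi\in\cT}|F_\psi^{(i)}(\sigma)|^2\ll_i\frac{\|F\|^2}{\rho^{2}},\qquad
\Big\|\sum_{\psi\in\cT}\psi(r)\omega_\psi(\log r)\Big\|^2\ll\sup_\sigma\sum_{\psi\in\cT}\big(|\omega_\psi|^2+|\omega_\psi'|^2\big).
\end{equation}
In particular $\|\Pi_\cT F\|\ll L^{\eta}\|F\|$. Write $\psi+n=(\chi,j+n)$. The first bound also holds for every translate $\cT+n$, since the twist can be absorbed in $F$.

\subsection{The spectrum of a block}
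A \emph{block} is a bounded function $\xi$ supported on the elements of $\cR\cap(Z,4Z]$ with $O(1)$ prime factors, where $y_7/2\le Z\le x^{o(1)}$. Its \emph{spectrum} is
\[
\Spec\xi:=\Big\{\psi\in\Psi(H):\ \max_u\Big|\sum_{g\le u}\frac{\xi(g)\overline{\psi(g)}}g\Big|>\frac1H\Big\}.
\]
For any Dirichlet convolution on $\cR$,
\begin{equation}\label{conv}
(\xi*G)_\psi(\sigma)=\sum_g\frac{\xi(g)\overline{\psi(g)}}gG_\psi(\sigma-\log g).
\end{equation}
So partial summation and \eqref{frame} show that, for thin $\cT\subset\Psi(H)\setminus\Spec\xi$,
\begin{equation}\label{offspec}
\sum_{\psi\in\cT}|(\xi*G)^{(i)}_\psi(\sigma)|^2\ll_i LH^{-2}\|G\|^2 .
\end{equation}
We shall use the mean value theorem [Mo, Chapters 6 and 7]
\begin{equation}\label{mvt}
\sum_{\chi\bmod Q}\int_{-T}^T\Big|\sum_{n\le X}a_n\chi(n)n^{it}\Big|^2dt\ll(QT+X)\sum|a_n|^2\qquad(T\ge1).
\end{equation}
With an extra factor $\log 2X$, it also holds for sums over $1$-spaced $t$.

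\begin{lemma}\label{spec}
We have $|\Spec\xi|\le H^{O(L/\log Z)}$. In particular $\Spec\xi$ is thin.
\end{lemma}
\begin{proof}
Fix $q\le H$ and round $u$ to a multiple of $Z/H^2$; there are $O(H^3)$ choices. Raise the sum to the power $i=\lceil2L/\log Z\rceil$. The result has length $(4Z)^i\ge x^2$ and coefficients at most $Z^{-i}\exp(O(i\log L))$. By the discrete form of \eqref{mvt}, its squared modulus has sum at most $\exp(O(i\log L))$ over $\psi$. Each element of the spectrum contributes at least $(2H)^{-2i}$.
\end{proof}

A \emph{test function of level} $W$, where $L\le W\le H^{O(1)}$, is a sum $\phi(r)=\sum_\psi\psi(r)\omega_\psi(\log r)$ over a thin subset of $\Psi(W)$, in which each $\omega_\psi(\log r)$ is supported on $x/D^2\le r\le2x$ and $\sum_\psi\sup|\omega_\psi^{(i)}|^2\ll_iW^{2i+2}$. Put $\langle G,\phi\rangle=x^{-1}\sum_{r\in\cR}G(r)\overline{\phi(r)}$.

\begin{lemma}\label{unif}
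Let $\xi$ be a block, $\|G\|\le L^{O(1)}$, $\cT$ thin, and $\phi$ a test function of level $W$. Then
\begin{equation}\label{unif1}
\langle\xi*\Pi_\cT G-\Pi_\cT(\xi*G),\phi\rangle\ll\exp(-\tfrac12L^{1-2\eta}).
\end{equation}
If moreover $\cT\supset\Spec\xi\cap\Psi(H')$, where $2W\le H'\le H$, then
\begin{equation}\label{unif2}
\langle\xi*(G-\Pi_\cT G),\phi\rangle\ll W^{O(1)}/H'.
\end{equation}
\end{lemma}
\begin{proof}
For each $\psi$ occurring in $\phi$ and each $n\in\Z$, put
\[
I(\psi,n)=\frac\rho x\int(\xi*G)_{\psi+n}(\sigma)\,e(n\sigma)\,\overline{\omega_\psi(\sigma)}\,e^\sigma d\sigma .
\]
By \eqref{termwise}, partial summation and \eqref{conv}, both $\langle\xi*\Pi_\cT G,\phi\rangle$ and $\langle\Pi_\cT(\xi*G),\phi\rangle$ equal $\sum_{\psi+n\in\cT}I(\psi,n)$, up to the error in \eqref{unif1}.

Since $V(0)=1$ and $V$ vanishes at the other integers, Poisson summation shows that $\langle\xi*G,\phi\rangle$ is the sum of all the $I(\psi,n)$. Two integrations by parts, Cauchy's inequality and \eqref{frame} give $\sum_\psi|I(\psi,n)|\ll W^{O(1)}(1+|n|)^{-2}$. This suffices for $|n|>H'/2$. If $|n|\le H'/2$ and $\psi+n\notin\cT$, then $\psi+n$ lies in $\Psi(H')\setminus\Spec\xi$, and \eqref{offspec} gains a factor $H^{-1}$.
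\end{proof}

\subsection{The effect of the shift}
\begin{lemma}\label{shift}
Let $W\in\{y_3,H\}$, and let $\phi(r)=\sum_\psi\psi(r)\omega_\psi(\log r)$ be a sum over a thin subset of $\Psi(W)$ with $\sum_\psi|\omega^{(i)}_\psi(\sigma)|^2\ll_iL^{O(1)}$. There is a function $\phi^*$ with the following properties.

\textup{(a)} If $a\in\cR$ and $a\le x^{o(1)}$, then $\sum_{a\mid n}|\phi^*(n)-\phi^\circ(n)|^2\le xL^{-\infty}/a$.

\textup{(b)} For each $s\le D$, the function $r\mapsto\phi^*(sr-\ell)$ agrees on $\cR$ with a test function of level $W^{O(1)}$.
\end{lemma}
\begin{proof}
Let $k_0=\lfloor L^{2\eta}\rfloor$. Let $\nu(r)=\sum\mu(d)$, summed over the $y$-smooth $d\mid r$ with fewer than $k_0$ prime factors. These $d$ are at most $y_3$. Put
\[
\phi^*(n)=w(n)\sum_{n=s_1r}\lambda_1(s_1)\nu(r)\phi(r),
\]
with $s_1\le D$ and $s_1$ $y$-smooth. By the Bonferroni inequalities, $|\nu(r)-\one_{r^-=1}|$ is at most the number of squarefree $y$-smooth $d\mid r$ with exactly $k_0$ prime factors. Over such $d,d'$,
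\[
\sum\frac1{[d,d']}\le e^{-20k_0}\prod_{p\le y}\Big(1+\frac{3e^{20}}p\Big)\ll D^{-19}.
\]
Now (a) follows from \eqref{bessel} and the triangle inequality in $s_1$.

For (b), fix $s_1$, $d$ and $\psi=(\chi,j)$, with $\chi$ of conductor dividing $q\ell$, and put $q'=s_1dq$. The function $\chi^*(n)=\one_{s_1d\mid n}\chi(n/s_1)\one_{(n/s_1,\ell)=1}$ has period $q'\ell$, and $\chi^*(rn)=\chi(r)\chi^*(n)$ for $r\in\cR$. Hence
\[
\chi^*(sr-\ell)=\chi(r)\chi^*(s-\ell\overline r),
\]
where $\overline r$ is the inverse modulo $q'\ell$. The last factor depends only on $r$ modulo $q'$, and we expand it in characters modulo $q'$. Next,
\[
e(j\log(sr-\ell))=e(j\log r)\,e(j\log(s-\ell/r)).
\]
Since $|j\ell|\le Wx$, the $i$-th derivative of the last factor in $\log r$ is $\ll_i(WL_0)^i$ on the support of $w(sr-\ell)$. As $q'\le W^3$, each resulting pair arises from at most $W^{O(1)}$ choices, and (b) follows.
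\end{proof}

\subsection{A mean square form of Hal\'asz's theorem}
We use a triple convolution, as in [G-H-S].

\begin{lemma}\label{halasz}
Let $\lambda$ be multiplicative with $|\lambda|\le\tau_m$, and let $\cT$ be thin. For $i=0,1$,
\[
\Big(\sum_{\psi\in\cT}|\lambda_\psi^{(i)}(\sigma)|^2\Big)^{1/2}\ll L^{-1+O(\eta)}\Big(1+\sup_{(\chi,j)\in\cT,\ t\in\mathbb R}(1+|t|)^2|t^i\widehat V(t)|P_\lambda(\chi,j+t)\Big).
\]
Consequently $\|\Pi_\cT\lambda\|\ll L^{-1+O(\eta)}\max P_\lambda(\chi,t)$, the maximum being over $(\chi,j)\in\cT$ and $|t-j|\le L$.
\end{lemma}
\begin{proof}
Let $z=\exp(L^{1-2\eta})$, and let $F_3$ be the restriction of $\lambda$ to the elements of $\cR$ with no prime factor $\le z$. The standard mean value bound gives $\|F_3\|^2\ll L^{-1+O(\eta)}$. Sort $r\in\cR$ by its largest prime factor up to $z$. Then $\lambda$ becomes the sum of $F_3$ and of convolutions $F_1*F_2*F_3$, one for each $1\le h\le1/\eta-3$. Here $F_1$ is $\lambda$ on the $y_h$-smooth elements of $\cR$, and $F_2$ is $\lambda$ on the integers $>1$ composed of primes of $\cP_h$.

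The term $F_3$ is covered by the dual of the second bound in \eqref{bessel}. In the other terms, Rankin's trick and \eqref{frame} let us restrict $F_1$ and $F_2$ to $[1,y_{h+2}]$ with error $L^{-\infty}$. We may then restrict $F_3$ to $|\log r-\sigma|\le3\log y_{h+2}$. With $\widetilde F(\psi,t)=\sum F(r)\overline{\psi(r)}e(-t\log r)/r$, we have
\[
(F_1*F_2*F_3)_\psi(\sigma)=\rho^{-1}\int\widehat V(t)e(t\sigma)\,\widetilde F_1\widetilde F_2\widetilde F_3(\psi,t)\,dt .
\]
Comparison with the Euler product gives $\widetilde F_1\ll L^{O(\eta)}P_\lambda(\chi,j+t)$. On any interval of length one, Gallagher's lemma gives
\[
\int|\widetilde F_2|^2dt\ll\frac{L^{O(\eta)}}{\log y_h},\qquad
\sum_{\psi\in\cT}\int|\widetilde F_3|^2dt\ll\frac{\log y_{h+2}}{\log z}\|F_3\|^2 .
\]
The first bound uses that the support of $F_2$ has density $O(1/\log y_h)$ in every dyadic interval. The second uses the dual of \eqref{bessel}. Their product is $L^{-2+O(\eta)}$. Cauchy's inequality with the weight $(1+|t|)^{-2}$ proves the first assertion. The second follows from \eqref{frame} and the decay of $\widehat V$.
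\end{proof}

\section{The bilinear estimate}
Suppose that
\begin{equation}\label{bands}
7\le i_1\le i_2-2,\qquad i_2\le\frac1{2\eta}-2,\qquad i_2+7\le i_3\le\frac1\eta-3 .
\end{equation}
In this section $a$ runs over $\cP_{i_3}\cap(A,2A]$, $c$ runs over $\cP_{i_2}\cap(C,2C]$, and $b$ runs over the products of $J$ distinct primes of $\cP:=\cP_{i_1}$ that lie in $(B,2B]$. Let $\alpha(a),\beta(p),\gamma(c)$ be bounded by $m$, and extend $\beta$ multiplicatively. Put $\xi(bc)=\beta(b)\gamma(c)$ and $Z=BC$. Both $\alpha$ and $\xi$ are blocks.

\begin{proposition}\label{bilinear}
Let $J$ be large in terms of $m$ and $\eta$. Let $|F|\le\tau_m$, $\|G\|\le L^{m^2}$ and $W\in\{y_3,H\}$. If $\cT$ is thin and $\Spec\alpha\cap\Psi(W)\subset\cT\subset\Psi(W)$, then
\[
\cB(\alpha*F,\xi*G)=\cB(\Pi_\cT(\alpha*F),\xi*G)+O(xL^{-10}).
\]
\end{proposition}

\subsection{Reduction to a quadratic form}
We normalize so that $|\alpha|,|\beta|,|\gamma|\le1$. By \eqref{offspec} and \eqref{triv} we may assume that $\cT=\Spec\alpha\cap\Psi(W)$. Write $\Pi=\Pi_\cT$.

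We first replace $\Pi(\alpha*F)$ by $\alpha*\Pi F$. By \eqref{conv}, their difference is, up to sign,
\[
\sum_a\alpha(a)\Big(\one_{a\mid r}-\frac1a\Big)\phi_a(r),\qquad
\phi_a(r)=\sum_{\psi\in\cT}\psi(r)\overline{\psi(a)}F_\psi\Big(\log\frac ra\Big).
\]
By Lemma \ref{shift}, its contribution to $\cB$ is at most $xL^{-\infty}$ plus $D^2$ times
\[
\max_{s}\sum_{r\in\cR}|G(r)|\,\Big|\sum_{g}\overline{\xi(g)}\sum_a\alpha(a)\Big(\one_{a\mid sgr-\ell}-\frac1a\Big)\phi_{a,s}(gr)\Big|,
\]
where the $\phi_{a,s}$ are test functions of level $H^{O(1)}$. Apply Cauchy's inequality, extend the sum to all $r$, and expand the square. Evaluate the sum over $r$ by \eqref{perron} in each class modulo $[a,a']$. Since $g,g'<A$, the mean of the two centred factors over these classes is $\one_{a=a'}(\one_{g=g'}/a-1/a^2)$. Two integrations by parts control the sum over $j,j'$. The sum of squares is therefore $\ll H^{O(1)}(x/Z)(Z+Z^2/A)$. The contribution to $\cB$ is $\ll xH^{O(1)}Z^{-1/2}=xL^{-\infty}$.

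Put $U=\alpha*(F-\Pi F)$ and $u=U^\circ$, so that $\sum|u(n)|^2\ll xL^{O(1)}$ and $|u|\le x^{o(1)}$. By Cauchy's inequality it is now enough to show that
\begin{equation}\label{goal}
\sum_{h\in\Z}\Big|\sum_g\overline{\xi(g)}u(gh-\ell)\Big|^2\ll xZL^{O(1)-J\eta/4}.
\end{equation}
The left side is convex in each $\beta(p)$, so we may assume, as in [Hu], that $|\beta(p)|=1$ for all $p\in\cP$.

A nonzero integer of size at most $x^2$ has at most $L^{J+1}$ divisors $g=bc$. Hence
\begin{equation}\label{abs}
\sum_{N}\Big(\sum_{g(n+\ell)=N}|\xi(g)u(n)|\Big)^2\ll xZL^{J+O(1)} .
\end{equation}
The same holds with $gn$ in place of $g(n+\ell)$, and we gain a factor $1/p$ if $g$ is restricted to multiples of $p$. For a function $\kappa$ on $\Z$, extended by zero to $\mathbb Q$, put
\[
\cQ(\kappa)=\sum_{(g,g')=1}\xi(g)\overline{\xi(g')}\sum_{n,n'}u(n)\overline{u(n')}\,\kappa\Big(\frac{g(n+\ell)-g'(n'+\ell)}\ell\Big).
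\]
Each $g$ has a factor in common with only $O(Z/y)$ of the $g'$. So the left side of \eqref{goal} is $\cQ(\kappa_0)+O(xZL^{-\infty})$, where $\kappa_0=\one_{\{0\}}$.

Let $Q=L^{10J}$ and $Y=\lfloor Z/Q^2\rfloor$. With $c_q$ denoting Ramanujan's sum, put
\[
\kappa_1(h)=\frac1Y\Big(1-\frac{|h|}Y\Big)_+\sum_{q\le Q}c_q(h),\qquad\kappa=\kappa_0-\kappa_1 .
\]
Then $\kappa_1\ll Q^4/Z$, and $\widehat\kappa_1$ is a sum of Fej\'er kernels of height one centred at the fractions of denominator at most $Q$. In particular $\widehat\kappa\ll1$, and
\begin{equation}\label{kappa}
\widehat\kappa(\theta)\ll Q^{-2}\quad\text{if }\|q\theta\|\le Q/Z\text{ for some }q\le Q .
\end{equation}

\subsection{Treating $\cQ(\kappa_1)$ by Dirichlet polynomials}
If a prime $p$ divides $g$ and $g'$, it divides the argument of $\kappa_1$. Since $\sum_{p\mid h}|\kappa_1(h)|\ll Q^2/p$, the bound \eqref{abs} lets us drop the condition $(g,g')=1$ with error $xZL^{-\infty}$. What remains is
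\[
\int_0^1\widehat\kappa_1(\ell\theta)\Big|\sum_{g,n}\xi(g)e(g\ell\theta)u(n)e(gn\theta)\Big|^2d\theta .
\]
Unless $\ell\theta$ is within $Q^4/Z$ of a fraction of denominator $q\le Q$, we have $\widehat\kappa_1(\ell\theta)\ll Q^{-2}$, and \eqref{abs} suffices. Near each such fraction, remove the variation of $e(g\ell\theta)$ by partial summation. For some $q\le Q$ and some block $\xi'$, the rest of the integral is at most
\begin{equation}\label{arcs}
Q^{O(1)}\sum_{h\bmod q\ell}\int_{|\theta|\le Q^4/Z|\ell|}\Big|\sum_N(\xi'*u)(N)\,e\Big(\frac{hN}{q\ell}+N\theta\Big)\Big|^2d\theta .
\end{equation}

For coefficients supported on $[X_1,X_2]$ and $T\ge1+X_2\Theta$, we have
\[
\int_{|\theta|\le\Theta}\Big|\sum a_Ne(N\theta)\Big|^2d\theta\ll\frac1{X_1}\int\Big|\sum a_NN^{it}\Big|^2\frac{dt}{1+t^2/T^2}.
\]
Indeed, the left side is $|\sum a_N\phi(N)|^2$ for some $\phi$ with $\|\phi\|_2=1$ and $\|\phi'\|_2\ll\Theta$. Cutting off $\phi(e^\sigma)$ smoothly outside $[\log X_1,\log X_2]$ gives a function $\phi_1$ with $\|\phi_1\|_2^2+T^{-2}\|\phi_1'\|_2^2\ll1/X_1$. Fourier inversion and Cauchy's inequality prove the claim.

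Apply this with $T=Q^5x/|\ell|$. Use orthogonality in $h$, and sort $N$ by $s_0=(N,q\ell)$, which is at most $D$. Then \eqref{arcs} is at most
\[
\frac{D^3}{xZ}\max_{s_0}\sum_{\chi\bmod q\ell/s_0}\int\Big|\sum_g\xi'(g)\chi(g)g^{it}\Big|^2\Big|\sum_nu(s_0n)\chi(n)n^{it}\Big|^2\frac{dt}{1+t^2/T^2}.
\]
By \eqref{mvt} for the sum over $n$, the part where $|t|>D^6T$, or where the sum over $g$ is below $Z/D^3$, is $O(xZ/D)$. By partial summation, the other $(\chi,t)$ lie in bounded intervals indexed by $\Spec\xi'\cap\Psi(D^7)$, which is thin.

Choose the worst $t$ in each interval and fix $n^-$. By duality, the $\ell^2$ norm of the sums over $n$ is at most $xD^{O(1)}|\langle U,\phi\rangle|$ for a test function $\phi$ of level $D^{O(1)}$. By \eqref{unif2} with $H'=y_3$, this is at most $xD^{O(1)}/y_3$. Hence $\cQ(\kappa_1)$ satisfies the bound in \eqref{goal}.

\subsection{Construction of a matrix for $\cQ(\kappa)$}
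Set
\[
K=\lfloor L^{\eta/2}\rfloor,\quad K'=\lfloor(\log L)^2\rfloor,\quad\Delta=\binom{K+J}J\asymp L^{J\eta/2},\quad k=\Big\lceil\frac{L^{1-\eta}}{\log C}\Big\rceil .
\]
By \eqref{bands}, products of $K+J$ primes of $\cP$ are $C^{o(1)}$, and $A\ge C^{10}$. By \eqref{bands} and Lemma \ref{spec},
\begin{equation}\label{ksize}
L^\eta\log C\le k\le L^{1-\eta},\qquad|\cT|\le e^{o(k)} .
\end{equation}
The first of these inequalities is the source of the term $E_1^+E_2^+$.

Write $u=w\cdot(\alpha*F_1)$, where $F_1(v)=\one_{v^-\le D}\lambda_1(v^-)(F-\Pi F)(v^+)$ for $x/(2AL_0)\le v\le2x/A$, and $F_1=0$ otherwise. Then $\sum|F_1|^2\ll L^{O(1)}x/A$. Let $\omega_\cP(v)$ count the primes of $\cP$ dividing $v$. Discard the values $|F|>e^{k/8}$, leaving $\Pi F$ unchanged, and discard the $v$ with $\omega_\cP(v)>K'$. The sum of squares of the change in $F_1$ is $xL^{-\infty}/A$. For $F$ this follows from divisor bounds, and for $\Pi F$ from \eqref{bessel} summed over products $d$ of $K'$ primes of $\cP$. By \eqref{abs} the effect on $\cQ(\kappa)$ is negligible, and now $|F_1|\le e^{k/4}$.

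Mellin inversion removes $w$ at a cost $L^{O(1)}$. It twists each occurrence of $\alpha$ and $F_1$ by a factor of modulus one. We leave these factors out of the notation, since only the sizes of $\alpha$ and $F_1$ matter from now on.

A \emph{state} is a quadruple $(N,a,f,c)$ in which $f$ is a product of $K+J$ distinct primes of $\cP$, and
\begin{equation}\label{state}
a\nmid N,\qquad f\mid N,\qquad\omega_\cP(N)\le K+J+K',\qquad c\mid N .
\end{equation}
Suppose that two states have $c\ne c'$, $f=db$ and $f'=db'$, where $d=(f,f')$ and $b,b'$ are as above. Give this pair the entry
\begin{equation}\label{entry}
\frac{\sqrt{bb'}}B\,\kappa\Big(\frac{Na'-N'a}{d\ell}+bc-b'c'\Big),
\end{equation}
and give every other pair the entry $0$. This defines a real symmetric matrix $\cA$. Let
\[
\Phi(N,a,f,c)=\beta(f)f^{-1/2}\gamma(c)F_1(N/fc)\overline{\alpha(a)} .
\]
Put $N=fcv$, $N'=f'c'v'$, $n=a'v$, $n'=av'$, $g=bc$ and $g'=b'c'$. Then $Na'-N'a=d(gn-g'n')$. Thus $\langle\cA\Phi,\Phi\rangle$ counts each term of $\cQ(\kappa)$ with weight $B^{-1}\sum1/d$, where $d$ runs over the products of $K$ distinct primes of $\cP$ coprime to $bb'$.

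The only terms missed have $a\mid v$ or $a'\mid v'$. In these, a prime exceeding $A$ divides $(gn-g'n')/\ell\ll Z$, so $gn=g'n'$. Only $\kappa_1$ contributes to them, and they are negligible by \eqref{abs}.

Let $\Sigma_i=\sum1/d$ over all products $d$ of $i$ distinct primes of $\cP$. Then $\Sigma_{i-1}\le i\Sigma_i$ for $i\le K$, and $\Delta\Sigma_{K+J}\le\Sigma_K\Sigma_J\le L\Sigma_K$. The weight above is therefore $B^{-1}\Sigma_K(1+O(L/y))$, and \eqref{goal} will follow from
\begin{equation}\label{goal2}
\langle\cA\Phi,\Phi\rangle\ll L^{O(1)}\Delta^{1/2}\,\Sigma_{K+J}Cx .
\end{equation}
Note that $\sum|\Phi|^2\ll L^{O(1)}\Sigma_{K+J}Cx$.

Let $\varpi=C^{1.01}/A^2$. For $t\in\Z$ and $\zeta\in[0,1)$, the \emph{window} $(t,\zeta)$ consists of the states with
\[
N=ta+\ell j,\qquad j\in\Z,\qquad|j/a-\zeta|\le\varpi .
\]
Let $\cA_{t,\zeta}$ be the restriction of $\cA$ to this window. Writing $\bz=(j,a)$, we have $(Na'-N'a)/\ell=\det(\bz,\bz')$. The fractions $j/a$ are reduced, so there are at most $C^3$ quadruples $(j,a,f,c)$. For fixed $\zeta$, the parameter $t$ enters only through the last three conditions of \eqref{state}. Call $\zeta$ \emph{good} if
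\[
\|a_0\zeta\|>C^{0.42}/A\quad\text{for all integers }1\le a_0\le AC^{-0.6}.
\]

\subsection{Bounds for a denser matrix}
Fix a window. Let $M$ be defined like $\cA_{t,\zeta}$, but without the condition $c\mid N$. Let $|M|$ be its entrywise absolute value. A \emph{slice} is the coordinate projection onto the indices with a given $c$ and with $c\mid t'a+\ell j$, for a given $t'$ modulo $c$. For a symmetric matrix $M$ on this index set, put
\[
m_0=\|M\|,\qquad m_1=\max_P\|MP\|,\qquad m_2=\max_{P,P'}\|PMP'\|,
\]
where $P,P'$ run over slices and the norms are operator norms.

\begin{lemma}\label{dense}
For every $\zeta$, the matrix $|M|$ has $m_0,m_1^2\le C^{1+o(1)}$ and $m_2\le C^{o(1)}$. If $\zeta$ is good, then both $M$ and $|M|$ have $m_1^2\ll\Delta C$ and $m_2\ll1$, and
\[
\|\,|M|\,\|\le CL^{O(J)},\qquad\|M\|\le C .
\]
\end{lemma}
\begin{proof}
Fix a row $(\bz,f,c)$. There are at most $\Delta$ choices of $d$. Given also $b'$, $c'$ and the argument of $\kappa$, we know $\det(\bz,\bz')$. This determines $a'$ modulo $a$, and hence $\bz'$. So the entries in the row with a given $c'$ have absolute sum $\ll\Delta BQ^2=C^{o(1)}$. Schur's test gives the first assertion.

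Now let $\zeta$ be good. The lattice $\Lambda_d=\{(j,a)\in\Z^2:d\mid ta+\ell j\}$ has index $d$. If two indices are joined through $d$, then $\bz,\bz'\in\Lambda_d$ and $|j/a-j'/a'|\ll dZ/A^2$. Consider a box
\begin{equation}\label{box}
|a|\le2A,\qquad|j-\zeta'a|\ll dZ/A,\qquad\text{where }|\zeta'-\zeta|\le\varpi .
\end{equation}
Since $\zeta$ is good, its dilate by $C^{-2/3}$ has no nonzero integer point. By Minkowski's second theorem, $\Lambda_d$ has a basis in which the points of the box have coordinates $\bs=(s_1,s_2)$ with
\begin{equation}\label{sides}
|s_i|\le S_i,\qquad S_1S_2\asymp Z,\qquad C^{1/3}\ll S_i\ll C^{2/3},
\end{equation}
and $\det(\bz,\bz')=d\det(\bs,\bs')$.

\emph{Row sums.} Consider first the entries coming from $\kappa_0$, for which $\det(\bz,\bz')=f'c'-fc$. This is nonzero modulo $c'$. Within one slice it therefore determines $\bz'$ modulo $c'$. Two solutions differ by $c'(j_0,a_0)$ with $|a_0|\le A/C$ and $|j_0-\zeta a_0|\le4C^{0.01}/A$, so they coincide because $\zeta$ is good. The equation then determines $f'$. Thus a row has at most one such entry in each slice.

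Similarly, given $d$ and $b'$, the determinant is congruent to the unit $-fc$ modulo $b'$, and $\bz'\in\Lambda_{b'}$. This determines $\bs'$ modulo $b'$. By \eqref{sides} there are $O(Z/B^2)$ possibilities for $\bs'$, and each determines $c'$. So the whole row has $O(\Delta C)$ such entries.

The entries coming from $\kappa_1$ are $O(Q^4/Z)$. Distinct fractions $j'/a'$ in one slice differ by at least $C/(4A^2)$, so a slice has at most $C^{0.01+o(1)}$ indices. The absolute row sum over a slice is thus at most $C^{-0.9}$. For each $d$ there are $O(Z)$ points $\bz'$, and by \eqref{state} each has at most $\binom{J+K'}J\le L$ values of $b'$. The full absolute row sum is therefore $\ll\Delta Q^4LC$.

Schur's test, applied to the two kinds of entries separately, gives every remaining assertion except the bound for $\|M\|$.

\emph{The norm of $M$.} Deleting the diagonal blocks $c=c'$ at most doubles a norm, so we may drop the condition $c\ne c'$. Write $M=\sum_dM_d$. Each index occurs in at most $\Delta$ of the $M_d$, so $\|M\|\ll\Delta\max\|M_d\|$. Cut the range of $j/a$ into intervals of length $\asymp dZ/A^2$, so that only neighbouring intervals interact. It is then enough to bound $M_d$ on a box \eqref{box}.

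For a unit vector $\phi$, put $\phi_{\bs,b}(\theta)=\sqrt{b/B}\sum_c\phi(\bs,b,c)e(c\theta)$. The bilinear form of $M_d$ is
\[
\int_0^1\widehat\kappa(\theta)\sum_{(b,b')=1}\sum_{\bs,\bs'}e(\theta\det(\bs,\bs'))\,\phi_{\bs,b}(b\theta)\overline{\phi'_{\bs',b'}(b'\theta)}\,d\theta .
\]
Let $R(\theta)=\min_{q\ge1}(q+Z\|q\theta\|)$ and $R_1=\frac12\min(R(\theta),C^{1/4})$. Dirichlet's theorem gives a reduced fraction with denominator $q\le Z/R_1$ and $\|q\theta\|\le R_1/Z$, and necessarily $q\ge R_1$. The matrix $e(\theta\det(\bs,\bs'))$ is a tensor product of two matrices of the form $e(\pm\theta s_1s_2')$. By Vinogradov's bilinear estimate, its norm is
\[
\ll L(Z/q+S_1+S_2+q)\ll LZ/R_1 .
\]
M\"obius inversion removes the condition $(b,b')=1$ at a cost $2^J$, and each $\bs$ has at most $L$ values of $b$. By Parseval's identity, the range $R(\theta)>C^{1/4}$ contributes $O(C^{0.8})$.

Next take the $\theta$ with $R\le R(\theta)<2R$, where $R\le C^{1/4}$. Let $r/q$ be the fraction at which the minimum defining $R(\theta)$ is attained. We claim that on the subset where $(q,b)=b_0$, the map $\theta\mapsto b\theta$ modulo $1$ is at most $b_0$-to-one. If $b\theta\equiv b\theta'$, then $\|br/q-br'/q'\|\le8R/C<1/(qq')$. So $br/q\equiv br'/q'$ and $\theta-r/q=\theta'-r'/q'$. This forces $q=q'$ and $r\equiv r'$ modulo $q/b_0$, as claimed. The integral of $|\phi_{\bs,b}(b\theta)|^2$ over this subset is thus at most $(b_0/b)\int_0^1|\phi_{\bs,b}|^2$.

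Before removing the condition $(b,b')=1$, split dyadically according to $(q,b)$ and $(q,b')$. That condition gives $(q,b)(q,b')\le q\le2R$. The range therefore contributes
\[
\ll L^4\,\frac ZR\,\frac{R^{1/2}}B\sup|\widehat\kappa|,
\]
the supremum being over the range. By \eqref{kappa}, the sum over dyadic $R$ is $\ll L^5CQ^{-1/2}$. This is $o(C/\Delta)$, and the lemma follows.
\end{proof}

\subsection{Sampling}
The next lemma is a block version of known bounds for random submatrices [R-V], [Tr1].

\begin{lemma}\label{sample}
For each $c$ choose a slice $X_c$ uniformly and independently, and put $X=\sum X_c$. If $M$ is symmetric and vanishes when $c=c'$, then
\[
\big(\mathbb E\|XMX\|^{2k}\big)^{1/k}\ll m_0^2/C^2+km_1^2/C+k^2m_2^2 .
\]
\end{lemma}
\begin{proof}
Let $Y_c$ be independent positive semidefinite matrices of dimension at most $e^k$, with $\|Y_c\|\le R$ and $\|\sum\mathbb EY_c\|\le\mu$. The matrix Chernoff inequality [Tr2, Theorem 1.1] gives $\mathbb P(\|\sum Y_c\|\ge s)\le e^{k-s/R}$ for $s\ge e^2\mu$. So the $L^k$ norm of $\|\sum Y_c\|$ is $O(\mu+kR)$. Note also that $\mathbb EX\le C^{-1}I$.

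Split the primes $c$ at random into two classes, and write $X=X'+X''$ accordingly. Then $XMX$ is four times the average of $X'MX''$, so it suffices to treat a fixed splitting. Conditionally on $X'$, apply the inequality to the matrices $X'MX_cMX'$ with $c$ in the second class. This bounds $\|X'MX''\|^2$ in $L^k$ by a constant times
\[
C^{-1}\|X'M\|^2+k\max_P\|X'MP\|^2 .
\]
Now apply it to $\sum MX_cM$ and to $\sum PMX_cMP$, with $c$ in the first class. This bounds $\|X'M\|^2$ in $L^k$ by $O(m_0^2/C+km_1^2)$, and $\|X'MP\|^2$ by $O(m_1^2/C+km_2^2)$. There are at most $e^k$ slices $P$, so the maximum costs only a constant.
\end{proof}

\begin{lemma}\label{mostt}
Fix $\zeta$, and let $t$ run over an interval of length at least $x^{0.9}$. Outside a proportion $O(e^{-k})$ of these $t$, we have $\|\,|\cA_{t,\zeta}|\,\|\le C^{0.001}$, and also $\|\cA_{t,\zeta}\|\le L\Delta^{1/2}$ if $\zeta$ is good.
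\end{lemma}
\begin{proof}
First let $t$ be uniform modulo the product of the primes of $\cP$ and the primes $c$. Its residues at $\cP$ determine $M$. Conditionally on these, $\cA_{t,\zeta}=XMX$ as in Lemma \ref{sample}. By Lemma \ref{dense}, the mean of $\Tr|\cA_{t,\zeta}|^{2k}$ is at most $C^{o(k)}$. For good $\zeta$ it is at most $L^{O(Jk)}$, and the mean of $\Tr\cA_{t,\zeta}^{2k}$ is at most $(O(k^2\Delta))^k$.

Each trace is a sum over sequences of $2k$ quadruples $(j,a,f,c)$. Each term is a fixed weight times the indicator that \eqref{state} holds for the whole sequence. Put $R=\lfloor kL^{\eta/2}\rfloor$. We claim that passing to the interval changes the probability of each such event by a factor $1+O(e^{-R/2})$.

The conditions $fc\mid N$ are either incompatible or place $t$ in one class to a squarefree modulus $q_0\le C^{3k}=x^{o(1)}$. Work within this class. Let $S$ be the set of pairs $(p,t\bmod p)$, where $p\in\cP$, $p\nmid q_0$, and $p$ divides one of the $2k$ numbers $N$. The indicator of the conditions on $\omega_\cP$ is a decreasing function $\Theta(S)$. So either it vanishes identically, or its mean for uniform $t$ is at least
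\[
\mathbb P(S=\emptyset)\ge\prod_{p\in\cP}(1-2k/p)\ge e^{-O(k\log L)}.
\]

Write $\Theta(S)=\sum_{S'\subset S}\vartheta(S')$, where $|\vartheta(S')|\le2^{|S'|}$. Keeping only $|S'|\le R$ makes an error at most $(1+3^R)\binom{|S|}R$. For uniform $t$, this has mean at most $(1+3^R)(2k\log L)^R/R!\le e^{-R}$. The truncated sum and this majorant are combinations of indicators of residue classes, with coefficients of total size $C^{O(R)}=x^{o(1)}$. Their means therefore change by $O(x^{-1/2})$ on passing to the interval. This proves the claim.

The mean of each trace thus changes by $O(e^{-R/2})$ times the mean of $\Tr|\cA_{t,\zeta}|^{2k}$. All three bounds persist, and the lemma follows from Markov's inequality and \eqref{ksize}.
\end{proof}

\subsection{Summing over the windows}
Give the windows the measure $(2\varpi)^{-1}\sum_t\int_0^1d\zeta$. A state determines $t$ modulo $\ell$, and replacing $t$ by $t+\ell$ lowers $j/a$ by one. So the windows containing a given state have measure one. Two states with a nonzero entry determine the same class of $t$, and the windows containing both have measure $1-O(C^{-0.009})$. Hence $\langle\cA\Phi,\Phi\rangle$ is the integral over the windows of
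\[
\langle\cA_{t,\zeta}\Phi,\Phi\rangle+O\big(C^{-0.009}\langle|\cA_{t,\zeta}|\,|\Phi|,|\Phi|\rangle\big).
\]
The function $\Phi$ vanishes on the window unless $|t+\ell\zeta|\le xC^2/A^2$. Apply Lemma \ref{mostt} to this interval. Since $|\Phi|\le e^{k/4}$, the exceptional $t$ contribute $O(xC^{8}e^{-k/2})$. This is negligible, as $\Sigma_{K+J}\ge1/C$. For the other $t$, the error term and the good $\zeta$ together contribute $O(L\Delta^{1/2}\sum|\Phi|^2)$.

The remaining $\zeta$ contribute at most $C^{0.001}$ times the sum of $|\Phi|^2$ over the states lying in some window with $\zeta$ not good. Such a state has $a\mid a_0N-\ell h_0$ for some integers $1\le a_0\le AC^{-0.6}$ and $|h_0|\le4C^{0.42}$. On the support of $\Phi$ we have $a_0N\ne\ell h_0$, because $N\ne0$, $c\mid N$ and $c\nmid\ell$. So for given $N,f,c$ there are only $O(LAC^{-0.18})$ possible $a$. The contribution is $\ll C^{-0.17}\Sigma_{K+J}Cx$.

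This proves \eqref{goal2}, and with it \eqref{goal} and Proposition \ref{bilinear}. \qed

\section{Proof of Theorems 1 and 2}
\subsection{Partitioning by the sizes of the prime factors}
Call the integers $7\le i\le1/\eta-3$ \emph{bands}. A band $i$ is \emph{rich} for $r$ if $r$ has at least $J$ prime factors in $\cP_i$, counted with multiplicity. For a set $I$ of bands, let $\lambda^I$ be the restriction of $\lambda$ to those $r\in\cR$ whose set of rich bands is $I$.

Form all the blocks $\alpha$ and $\xi$ of the shapes in \S3, in any bands, with coefficients $\lambda_1$ or $\lambda_2$ and with $A,B,C$ powers of two. Let $\cT$ be the union of their spectra and the trivial pair $(1,0)$. It is thin by Lemma \ref{spec}. Put $\Pi=\Pi_\cT$ and $E=E_1+E_2+E_1^+E_2^+$. We shall prove that
\begin{equation}\label{pattern}
\cB(\lambda_1^{I_1},\lambda_2^{I_2})=\cB(\Pi\lambda_1^{I_1},\Pi\lambda_2^{I_2})+O(xL^{-2+O(\eta)}E)
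\end{equation}
for all $I_1,I_2$. Call this pair \emph{generic} if both sets have at least ten elements, and one of them has three elements not exceeding $1/(2\eta)-2$.

\subsection{Treating the generic pairs by the bilinear estimate}
By symmetry, assume that the third smallest element of $I_2$ is at most that of $I_1$. Let $i_1,i_2$ be the first and third elements of $I_2$, and let $i_3$ be the tenth element of $I_1$. Then \eqref{bands} holds.

From an integer counted by $\lambda_2^{I_2}$, select $J$ primes of $\cP_{i_1}$ and one of $\cP_{i_2}$, and divide by the number of possible selections. For squarefree integers, this number and the richness conditions depend only on the cofactor. This is Ramar\'e's identity. It expresses $\lambda_2^{I_2}$ as a sum of $O(L^2)$ convolutions $\xi*G$ with $|G|\le\tau_m$. The error is supported on multiples of squares of primes above $y$, and has norm $L^{-\infty}$. In the same way, $\lambda_1^{I_1}$ is a sum of $O(L)$ functions $F_0=\alpha*F$ with $|F|\le\tau_m$, up to an error of norm $L^{-\infty}$.

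Let $\Pi_0=\Pi_{\cT\cap\Psi(y_3)}$, and let $\approx$ denote equality up to $O(xL^{-10})$. Then
\begin{align*}
\cB(F_0,\xi*G)&\approx\cB(\Pi_0F_0,\xi*G)\approx\cB(\Pi_0F_0,\xi*\Pi G)\\
&\approx\cB(\Pi F_0,\xi*\Pi G)\approx\cB(\Pi F_0,\Pi(\xi*G)).
\end{align*}
The first step is Proposition \ref{bilinear} with $W=y_3$. The second follows from Lemma \ref{shift} with $W=y_3$ and from \eqref{unif2} with $H'=H$. In the third, both sides are $\approx\cB(F_0,\xi*\Pi G)$, by Proposition \ref{bilinear} with the two values of $W$. The last follows from Lemma \ref{shift} with $W=H$ and from \eqref{unif1}. Summing over the blocks gives \eqref{pattern}.

\subsection{Treating the other pairs by the sieve}
Let $E_i(I)$ be the part of the product $E_i$ coming from the bands in $I$. A single band contributes $L^{O(\eta)}$, and so do the primes outside all bands. If $(I_1,I_2)$ is not generic, it follows that
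\[
E_1(I_1)E_2(I_2)\ll L^{O(\eta)}E .
\]
Multiply $|\lambda_i(r)|$ by $\eta$ for each prime factor of $r$ in a band outside $I_i$. This gives a multiplicative majorant of $|\lambda_i^{I_i}|$, up to a constant. By \eqref{sieve}, the left side of \eqref{pattern} is $\ll xL^{-2+O(\eta)}E$.

Next apply inclusion and exclusion to the rich bands. This writes $\lambda_i^{I_i}$ as a signed sum of $O(1)$ convolutions $\upsilon*\lambda'$. Here $\lambda'$ is $\lambda_i$ with the primes of certain bands removed, including all bands outside $I_i$. The function $\upsilon$ is $\lambda_i$ on the products of fewer than $J$ primes from each of those bands. So $\upsilon$ is supported on $[1,x^{o(1)}]$, and $\sum|\upsilon(r)|/r\le L^{o(1)}$. By \eqref{conv}, \eqref{frame} and Lemma \ref{halasz},
\[
\|\Pi\lambda_i^{I_i}\|\ll L^{-1+O(\eta)}E_i(I_i).
\]
Now \eqref{triv} gives \eqref{pattern} in this case too.

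\subsection{Extracting the main term}
Summing \eqref{pattern} over the $O(1)$ pairs and using \eqref{SB}, we obtain
\begin{equation}\label{master}
S_\ell(x)=\cB(\Pi\lambda_1,\Pi\lambda_2)+O(xL^{-2+O(\eta)}E).
\end{equation}
Lemma \ref{halasz} gives $\|\Pi\lambda_i\|\ll L^{-1+O(\eta)}P_i$. With \eqref{triv}, this proves Theorem 2.

Let $\psi\in\cX_i$. The primes outside the bands contribute only $L^{O(\eta)}$ to $P_{\lambda_i}(\chi,t)$. Since $\eta$ is small in terms of $\eps$, some interval of primes within one dyadic block of a band contributes at least $1/L$ to the sum defining it. By partial summation, $\psi$ is in the spectrum of that block. Hence $\cX_i\subset\cT$. By Lemma \ref{halasz},
\[
\|\Pi\lambda_i-\Pi_{\cX_i}\lambda_i\|\ll L^{-1+\eps/2+O(\eta)},\qquad
\|\Pi\lambda_i\|+\|\Pi_{\cX_i}\lambda_i\|\ll L^{-1+O(\eta)}E_i .
\]
By \eqref{triv}, we may replace $\Pi\lambda_i$ by $\Pi_{\cX_i}\lambda_i$ in \eqref{master} with error $O(xL^{-2+\eps}(E_1+E_2))$. This proves Theorem 1. \qed

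\section{Proof of Corollary 3}
We may assume that $\lambda_i\ge0$. Let $\chi$ be primitive of conductor at most $H\ell$, and let $|t|\le x^2$. If $\chi\ne1$ or $|t|\ge1$, then
\[
\max_{z\le x}\exp\Big(\operatorname{Re}\sum_{p\le z}\frac{\overline{\chi(p)}}{p^{1+2\pi it}}\Big)\le L^{\vartheta+o(1)} .
\]
The zero-free half-plane of [O3] gives this with $\vartheta=0$, by Littlewood's argument. For $\ell\le\exp(L^{2/3})$, the Vinogradov--Korobov bound for $L(s,\chi)$ on $\operatorname{Re}s\ge1$ gives it with $\vartheta=2/3$. If $\chi=1$ and $|t|\le1$, the left side is $O(1/|t|)$.

Put $\delta'=(1-\vartheta)\delta$ and write $\lambda_i(p)=\delta+(\lambda_i(p)-\delta)$. In the two cases we get, respectively,
\[
P_{\lambda_i}(\chi,t)\le E_iL^{-\delta'+o(1)},\qquad|t|P_{\lambda_i}(1,t)\ll E_iL^{-\delta}.
\]
By the choice of $V$, the transform $\widehat V$ vanishes at the nonzero integers. So Lemma \ref{halasz} bounds by $E_iL^{-1-\delta'+O(\eta)}$ both the norm of the terms $\psi\ne(1,0)$ in $\Pi\lambda_i$ and the derivative of $(\lambda_i)_{(1,0)}$. Only $\sigma=L+O(L^{2\eta})$ occurs in $\cB$. Put $\mu_i=(\lambda_i)_{(1,0)}(L)$, which is $\ll E_iL^{-1+O(\eta)}$. Then \eqref{master} and \eqref{triv} give
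\[
S_\ell(x)=\mu_1\mu_2\,\cB(1,1)+O(xE_1E_2L^{-2-\delta'+O(\eta)}),
\]
where we have used $E\ll E_1E_2L^{-\delta}$.

As in \eqref{SB}, we have $\cB(1,1)=\sum_{n\le x}\lambda_1(n^-)\lambda_2((n+\ell)^-)+O(xL^{-5})$. Write each factor as a sum over $y$-smooth divisors, and discard the divisors above $x^{1/3}$ by Rankin's trick. The Chinese remainder theorem gives
\[
\cB(1,1)=x\prod_{p\le y}\mathbb E\,\lambda_1(p^{v_p(n)})\lambda_2(p^{v_p(n+\ell)})+O(xL^{-5}).
\]
Apply the same formulas to the pair $(\lambda_i,1)$. The constant function has local mean $1+O(L^{-\infty})$ by \eqref{termwise}, so
\[
\frac1x\sum_{n\le x}\lambda_i(n)=\mu_i\prod_{p\le y}\mathbb E\,\lambda_i(p^{v_p(n)})+O(E_iL^{-1-\delta'+O(\eta)}).
\]
The factor of $\mathfrak S$ at $p$ is $1+O(p^{-2})$ if $p\nmid\ell$, and $1+O(p^{-1})$ otherwise. Thus $\mathfrak S\le L^{o(1)}$, and the primes above $y$ contribute a factor $1+O(L^{-\infty})$. The asymptotic formula follows.

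It remains to show that the exponent is sharp. Take $\ell=1$, let $\lambda_1=\delta$ on all prime powers, and let $\lambda_2(n)$ be $2$ for even $n$ and $1$ for odd $n$. Now change $\lambda_1(p)$ to $2$ at each prime of $(x/2,x]$. This leaves $\mathfrak S$ unchanged. Each change adds $2(2-\delta)$ to the sum, and adds
\[
(2-\delta)\frac{2+\delta}{1+\delta}+o(1)
\]
to the main term. So for one of the two functions $\lambda_1$, the error is $\gg_\delta x/L\asymp xE_1E_2L^{-2-\delta}$. \qed

\begin{thebibliography}{G-H-S}
\bibitem[G-H-S]{GHS} A. Granville, A. J. Harper and K. Soundararajan, \emph{A new proof of Hal\'asz's theorem, and its consequences}, Compos. Math. 155 (2019).
\bibitem[H-R]{HR} H. A. Helfgott and M. Radziwi\l\l, \emph{Expansion, divisibility and parity}, arXiv:2103.06853.
\bibitem[He]{He} K. Henriot, \emph{Nair--Tenenbaum bounds uniform with respect to the discriminant}, Math. Proc. Cambridge Philos. Soc. 152 (2012); erratum, 157 (2014).
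\bibitem[Ho]{Ho} R. Holowinsky, \emph{Sieving for mass equidistribution}, Ann. of Math. 172 (2010).
\bibitem[H-S]{HS} R. Holowinsky and K. Soundararajan, \emph{Mass equidistribution for Hecke eigenforms}, Ann. of Math. 172 (2010).
\bibitem[Hu]{Hu} S. D. Hughes, \emph{Two-point Chowla and multiplicative functions at shifted primes}, arXiv:2612.15815.
\bibitem[I-K]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem[Li]{Li} J. D. Lichtman, \emph{Improved bounds for the binary Chowla conjecture}, arXiv:2611.28392.
\bibitem[M-R]{MR} K. Matom\"aki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016).
\bibitem[Mo]{Mo} H. L. Montgomery, \emph{Topics in Multiplicative Number Theory}, Lecture Notes in Math. 227, Springer, 1971.
\bibitem[N-T]{NT} M. Nair and G. Tenenbaum, \emph{Short sums of certain arithmetic functions}, Acta Math. 180 (1998).
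\bibitem[O1]{O1} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint, 2026, github.com/openai/math.
\bibitem[O2]{O2} OpenAI, \emph{The Poisson--Dirichlet law for prime predecessors}, preprint, 2026.
\bibitem[O3]{O3} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 2026, github.com/openai/math.
\bibitem[Pi]{Pi} C. Pilatte, \emph{Improved bounds for the two-point logarithmic Chowla conjecture}, arXiv:2310.19357.
\bibitem[R-V]{RV} M. Rudelson and R. Vershynin, \emph{Sampling from large matrices: an approach through geometric functional analysis}, J. ACM 54 (2007).
\bibitem[Ta]{Ta} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016).
\bibitem[Tr1]{Tr1} J. A. Tropp, \emph{Norms of random submatrices and sparse approximation}, C. R. Math. Acad. Sci. Paris 346 (2008).
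\bibitem[Tr2]{Tr2} J. A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. 12 (2012).
\bibitem[Wa]{Wa} M. N. Walsh, \emph{Shifted convolutions of divisor functions}, arXiv:2610.40439.
\end{thebibliography}
\end{document}
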